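\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\zz}{\mathbb Z}
\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\ff}{\mathbb F}
\newcommand{\laz}{\mathbb L}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\fil}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{Smooth forms and cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

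\begin{abstract}
Serre asked whether a $C_n$-field has cohomological dimension at most $n$. We show that the answer is negative, for every $n\geq 1$, if the condition $C_n$ is imposed on non-singular forms only. The reason is that, in characteristic zero and for $p\geq 5$, a smooth hypersurface of degree $d$ in $\pp^N$ with $N\geq d^n$ splits no non-zero element of $K^M_{n+1}/p$. The same holds for complete intersections, and for $p=3$ with one more variable. We deduce this from a general restriction on the cohomology of splitting varieties, obtained with the help of Morava K-theory. Serre's question for arbitrary forms is not settled here.
\end{abstract}

\section{Introduction}

This article compares two ways of measuring the dimension of a field $F$. One is the cohomological dimension $\cd(F)$. The other is Diophantine: $F$ is a {\it $C_n$-field} if every hypersurface of degree $d$ in $\pp^N_F$ with $N\geq d^n$ has a rational point. Serre \cite[II.4.5]{Se} asked whether $C_n$ implies $\cd(F)\leq n$.

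The answer is positive for $n\leq 1$, and for $n=2$ by the work of Merkurjev and Suslin \cite{MS82,Su}. At the prime $2$ it is positive for all $n$, by the Milnor conjecture \cite{Vo03}. For odd $p$, Krashen and Matzri \cite{KrM} bounded $\cd_p(F)$ by a linear function of $n$ whose slope depends on $p$, and obtained $\cd_3(F)\leq n$ for $n\leq 4$. The opposite implication fails, as the examples of Ax \cite{Ax}, Merkurjev \cite{Me} and Colliot-Th\'el\`ene--Madore \cite{CTM} show.

The positive results all come from a form in many variables which can have a zero only when a given symbol vanishes. For $p=2$ it is the Pfister form, which is non-singular. For odd $p$ and $n\leq 2$ it is built from a norm or a reduced norm, and is singular. So one may ask whether non-singular forms suffice at odd primes, as they do at $2$. We show that they do not. For every $n\geq 1$ there is a field of cohomological dimension $n+1$ over which every smooth complete intersection of multidegree $(d_1,\ldots,d_r)$ in $\pp^N$ with
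\begin{equation}\label{range}
d_1^n+\ldots+d_r^n\leq N
\end{equation}
has a rational point (Corollary \ref{main}). Singularities of large enough codimension may be allowed, and there is no condition on forms of degree prime to a chosen prime $p\geq5$ (Theorem \ref{field}). This falls short of answering Serre's question as he posed it, since we cannot treat all singular forms. For $n\leq 2$ some restriction on the singularities is unavoidable.

The field is built as a tower of function fields, following Merkurjev \cite{Me}. The main point is that no class of degree $n+1$ is lost along the way. We prove that, for a smooth complete intersection $X$ satisfying (\ref{range}) over a field $F$ of characteristic zero, and for a prime $p\geq5$, the map
$$
K^M_j(F)/p\longrightarrow K^M_j(F(X))/p
$$
is injective for all $j\leq n+1$ (Theorem \ref{ci} and Corollary \ref{ci-range}). For $p=3$ this holds when the inequality (\ref{range}) is strict, and the norm form of an Albert algebra shows that strictness cannot be dropped (Example \ref{albert}). For $n=1$ the statement is classical, by the Lefschetz theorem for the Picard group. In general, it is an odd counterpart of the fact that a quadratic form of dimension greater than $2^{n+1}$ splits no non-zero symbol of degree $n+1$. The degree $n+1$ is the critical one. A smooth hypersurface of degree $p$ in $\pp^{p^n}$ is a $\nu_n$-variety, just as the norm variety of such a symbol is, so Rost's degree formula does not exclude a rational map between them.

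We distinguish the two by their topology. Suppose that a smooth variety $X$ receives a map from a smooth projective $Y$ whose class in the coefficient ring of the Morava K-theory $K(n)$ is non-zero. Theorem \ref{criterion} says that, if $X$ splits a non-zero class of degree $n+1$, then $X$ has a cohomology class of degree at most $2\dim(Y)/(p-1)$ which does not come from a cycle over the ground field. For the complete intersections above, the weak Lefschetz theorem leaves no room for such a class. The proof lifts Rost's special correspondence \cite{Ro} to algebraic cobordism and reads it in $K(n)$. The cobordism of Rost motives was studied by Vishik--Yagita \cite{VY} and Yagita \cite{Ya}, and Proposition \ref{KV} is a simple statement of the same kind. The principle that $K(n)$ is sensitive to Galois cohomology of degree $n+1$ was developed by Sechin--Semenov \cite{SS}.

\section{Norm varieties and their Morava K-theory}

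All fields have characteristic zero. We fix an odd prime $p$ and an integer $n\geq1$, and put
$$
D=p^n-1,\qquad b=\frac{p^n-1}{p-1}.
$$
An integral variety $X/F$ {\it splits} a class $x\in K^M_j(F)/p$ if $x$ vanishes over $F(X)$. By the transfer argument, algebraic extensions of degree prime to $p$ are injective on $K^M_*/p$.

\subsection{Norm varieties}

We collect what we need about the standard norm varieties of Rost. Their construction and part (1) are in \cite{SJ}, part (2) is \cite[Theorem 2.1]{MS10}, and part (3) is proved in \cite{Ro} using the results of \cite{Vo11}. For (1) and (3) in the form given here, see also \cite[Section 4 and Appendix SC]{KM}.

\begin{thm}\label{norm}
Let $F$ contain a primitive $p$-th root of unity, and let $\gamma\in K^M_{n+1}(F)/p$ be a non-zero symbol. There is a smooth projective geometrically irreducible variety $V/F$ of dimension $D$ with the following properties.
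\begin{itemize}
\item[$(1)$] For any extension $E/F$, we have $\gamma_E=0$ if and only if $V_E$ has a zero-cycle of degree prime to $p$.
\item[$(2)$] If $\gamma_E\neq0$, then $\gamma_E$ generates the kernel of $K^M_{n+1}(E)/p\to K^M_{n+1}(E(V))/p$.
\item[$(3)$] There are $\sigma\in\CH^b(V\times V)$ and $\eta\in\CH^b(V_{F(V)})$ such that $\sigma_{F(V)}=1\times\eta-\eta\times1$ and the degree of $\eta^{p-1}$ is prime to $p$.
\end{itemize}
\end{thm}

The second assertion below is proved by an argument of Orlov--Vishik--Voevodsky \cite{OVV}.

\begin{cor}\label{symbol}
\begin{itemize}
\item[$(1)$] The variety $V$ splits no non-zero class of degree $j\leq n$.
\item[$(2)$] Over any field $F$, a non-zero class $x\in K^M_{n+1}(F)/p$ becomes a non-zero symbol over some finitely generated extension containing the $p$-th roots of unity.
\end{itemize}
\end{cor}

\begin{proof}
(1) Let $V$ split $x$, and put $E=F(t_1,\ldots,t_{n+1-j})$. Then $x\cdot\{t_1,\ldots,t_{n+1-j}\}$ is a multiple of $\gamma_E$ by Theorem \ref{norm}(2). The iterated residue in the variables $t_i$ sends the first class to $\pm x$ and the second one to zero.

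(2) Adjoin the roots of unity and write $x$ as a sum of symbols. Kill these symbols one after another by function fields of norm varieties, skipping those which are already zero. Over the last field of this tower where $x$ is non-zero, it is a multiple of the next symbol, by Theorem \ref{norm}(2). A multiple of a symbol is a symbol.
\end{proof}

For the rest of this section, $F$ is finitely generated over $\qq$, and $\gamma,V,\sigma,\eta$ are as in Theorem \ref{norm}. We choose an embedding $F(V)\subset\cc$. For a smooth quasi-projective $Z/F$ we write $H^*(Z)=H^*(Z(\cc),\ff_p)$, and denote by $C^*(Z)\subset H^*(Z)$ the image of $\CH^*(Z)$. We keep the letter $\eta$ for the class of $\eta$ in $H^{2b}(V)$. So the class of $\sigma$ is $1\otimes\eta-\eta\otimes1$, and $\eps=\int_V\eta^{p-1}$ is a non-zero element of $\ff_p$.

\begin{lem}\label{nonrat}
For $1\leq j\leq p-1$, the class $\eta^j$ does not belong to $C^*(V)$.
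\end{lem}

\begin{proof}
Suppose that it is the class of $\beta\in\CH^{jb}(V)$. Then the push-forward of $(\beta\times1)\cdot\sigma^{p-j}$ to the second factor has the class $\pm(p-j)\eps\cdot\eta$. The $(p-1)$-st power of this cycle is a zero-cycle on $V$ of degree prime to $p$. As $\gamma\neq0$, this contradicts Theorem \ref{norm}(1).
\end{proof}

\subsection{Rational elements in Morava K-theory}

Let $K(n)$ be the topological Morava K-theory at $p$, and $k(n)$ its connective version; see \cite{Wu}. As $p$ is odd, these are homotopy commutative ring spectra, and there are ring maps $MU\to k(n)\to K(n)$ and $k(n)\to H\ff_p$. The coefficient ring of $K(n)$ is the graded field
$$
K=\ff_p[v,v^{-1}],\qquad \deg(v)=-2D,
$$
and the $p$-series of its formal group law begins with $vx^{p^n}$. We write $K^*(Z)=K(n)^*(Z(\cc))$. There is a K\"unneth isomorphism $K^*(Z\times Z')=K^*(Z)\otimes_KK^*(Z')$. We denote by $\fil^i\subset K^*(Z)$ the ideal of elements which vanish on the $(i-1)$-skeleton. This filtration is finite, natural and multiplicative.

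Let $\Omega^*$ be algebraic cobordism. We use three results of Levine--Morel \cite{LM}.
\begin{itemize}
\item There is a ring homomorphism $\Omega^*(Z)\to MU^{2*}(Z(\cc))$ which commutes with pull-backs and projective push-forwards, and lifts the cycle class map.
\item The map $\Omega^c(Z)\to\CH^c(Z)$ is surjective.
\item If $Z$ is irreducible, then $\Omega^*(Z)$ is generated over the Lazard ring $\laz=\Omega^*(F)=MU^{2*}$ by $1$ and by elements of positive codimension.
\end{itemize}

\begin{defi}
Let $R(Z)\subset K^*(Z)$ be the $K$-span of the image of $\Omega^*(Z)$. We call its elements {\it rational}.
\end{defi}

Rational elements form a commutative graded $K$-algebra, and are preserved by pull-backs and projective push-forwards along $F$-morphisms.

\begin{prop}\label{KV}
There is an isomorphism of $K$-algebras $K\otimes H^*(V)\cong K^*(V)$. Let $T=K[\eta]/(\eta^p)$ be the subalgebra of $K^*(V)$ generated by $\eta$ under this identification. Then:
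\begin{itemize}
\item[$(1)$] For $i>0$, the images of an element of $MU^i(V(\cc))$ in $H^i(V)$ and in $K^i(V)$ agree.
\item[$(2)$] $T\cap R(V)=K$.
\item[$(3)$] There is a correspondence $\pi\in\Omega^D(V\times V)$ such that $\pi_*K^*(V)\subset T$ and $\pi_*(\eta)=\eps\eta$.
\end{itemize}
\end{prop}

\begin{proof}
We have the exact sequence
$$
k(n)^{i+2D}(V)\longrightarrow k(n)^i(V)\longrightarrow H^i(V)\longrightarrow k(n)^{i+2D+1}(V).
$$
As $V(\cc)$ has dimension $2D$, the outer terms vanish for $i>0$. The maps $H^i(V)\cong k(n)^i(V)\to K^i(V)$ for $i>0$, together with $1\mapsto1$, define a ring homomorphism $H^*(V)\to K^*(V)$ for which (1) holds. The differentials of the Atiyah--Hirzebruch spectral sequence for $K^*(V)$ have length at least $2D+1$, so they vanish. Since the image of $u\in H^*(V)$ is detected there by $u$, the $K$-linear extension of our homomorphism is an isomorphism.

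(2) The $\laz$-module $\Omega^*(V)$ is generated by $1$ and by elements of positive codimension. By (1), this gives $R(V)=K\otimes C^*(V)$. Since $C^*(V)$ is a graded subspace of $H^*(V)$, Lemma \ref{nonrat} shows that it meets $\ff_p[\eta]$ in $\ff_p$.

(3) Let $\pi$ be any lift of $\sigma^{p-1}$. Its class in $H^*(V\times V)$ is
$$
(1\otimes\eta-\eta\otimes1)^{p-1}=\sum_{j=0}^{p-1}\eta^j\otimes\eta^{p-1-j}.
$$
Hence $\pi_*$ maps $H^*(V)$ to $\ff_p[\eta]$ and $\eta$ to $\eps\eta$. The actions of $\pi$ on $H^*(V)$, $k(n)^*(V)$ and $K^*(V)$ preserve degrees and are compatible. So the actions on $H^i(V)$ and on its image in $K^i(V)$ agree for $i>0$. It remains to consider $\pi_*(1)$. It belongs to $K^0(V)=\ff_p\cdot1\oplus\ff_p\cdot v\eta^{p-1}$, which is contained in $T$.
\end{proof}

\section{Cohomology of splitting varieties}

Now $F$ is again any field of characteristic zero.

\begin{defi}
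For a smooth projective equidimensional $Y/F$, let $\chi_n(Y)\in K$ be the image of its cobordism class under $\laz=MU^{2*}\to K$.

A smooth quasi-projective $X/F$ is {\it algebraic below $m$} if, for all $i<m$, the group $H^i_{et}(X_{\overline F},\zz/p)$ is spanned by the classes of cycles defined over $F$. In particular, it is then zero for odd $i<m$.
\end{defi}

Here Tate twists are trivialised by a choice of a root of unity in $\overline F$. The element $\chi_n(Y)$ depends only on the Chern numbers of $Y$. Both notions are preserved by field extensions.

\begin{lem}\label{approx}
Let $F\subset\cc$, and let $X$ be algebraic below $m$. Then $K^*(X)=R(X)+\fil^m$.
\end{lem}

\begin{proof}
Let $i<m$. The quotient $\fil^i/\fil^{i+1}$ is a subquotient of $K\otimes H^i(X)$, so it vanishes for odd $i$. For even $i$, the comparison of \'etale and singular cohomology gives $H^i(X)=C^i(X)$. Hence every $u\in H^i(X)$ lifts to $\Omega^{i/2}(X)$. The image of this lift in $K^i(X)$ is a rational element of $\fil^i$ detected by $u$. Thus $\fil^i\subset R(X)+\fil^{i+1}$, and we conclude by induction.
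\end{proof}

The following result is the core of the article.

\begin{thm}\label{criterion}
Let $X/F$ be a smooth quasi-projective geometrically irreducible variety which is algebraic below $m$. Suppose that there is a morphism $f:Y\to X$ from a smooth projective equidimensional variety such that
$$
\chi_n(Y)\neq0\qquad\text{and}\qquad (p-1)m>2\dim(Y).
$$
Then $K^M_j(F)/p\to K^M_j(F(X))/p$ is injective for all $j\leq n+1$.
\end{thm}

\begin{proof}
Suppose that $X$ splits a non-zero class $x$ of degree $j\leq n+1$. Adjoining variables $t_i$ to $F$ and multiplying $x$ by $\{t_1,\ldots,t_{n+1-j}\}$, we may assume that $j=n+1$. The morphism $f$, the class $x$, its vanishing over $F(X)$, and finitely many cycles which span the cohomology below $m$ all descend to a finitely generated subfield of $F$. By Corollary \ref{symbol}(2), we may therefore assume that $F$ is finitely generated, contains the $p$-th roots of unity, and that $x=\gamma$ is a non-zero symbol. We use the notation of the previous section. Note that $m\geq1$.

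\smallskip
{\it Step 1. There is a rational element
$$
s=\sum_{i=0}^{p-1}s_i\otimes\eta^i\ \in\ K^*(X)\otimes_KT\ \subset\ K^*(X\times V)
$$
of degree $2b$ such that $s_1$ restricts to an element of $\ff_p^{\times}$ at a point of $X(\cc)$.}

Since $X$ splits $\gamma$, there is a zero-cycle on $V_{F(X)}$ of some degree $\mu$ prime to $p$. Its closure is a correspondence $z\in\CH^D(X\times V)$. The class of $z$ restricts to $\mu$ times the class of a point on each fibre $\{pt\}\times V(\cc)$. So the class of $\sigma\circ z\in\CH^b(X\times V)$ restricts there to $\mu\eta$. Lift $\sigma\circ z$ to $\zeta\in\Omega^b(X\times V)$, and let $s$ be the image of $\pi\circ\zeta$ in $K^*(X\times V)$. It is obtained from the image of $\zeta$ by applying $1\otimes\pi_*$. By Proposition \ref{KV}(1) and (3), it lies in $K^*(X)\otimes_KT$ and restricts to $\mu\eps\eta$ on a fibre. This proves the claim.

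\smallskip
{\it Step 2. Separation of the rational coefficients.}

By Lemma \ref{approx}, we can write $s_i=g_i+e_i$ with homogeneous $g_i\in R(X)$ and $e_i\in\fil^m$. All these elements have even degree, so they commute. Subtracting the rational element $g_0\otimes1$ from $s$, we may assume that $g_0=0$. Then
$$
s=g+e,\qquad g=\sum_{i\geq1}g_i\otimes\eta^i,\qquad e\in\fil^m\otimes_KT.
$$
As $X(\cc)$ is connected, $g_1$ is the sum of an element of $\ff_p^{\times}$ and a rational element of the nilpotent ideal $\fil^1$. So $g_1$ is invertible in $R(X)$. For $1\leq j\leq p-1$ we have
\begin{equation}\label{powers}
g^j=\sum_{i=j}^{p-1}g_{j,i}\otimes\eta^i,\qquad\text{with }g_{j,i}\in R(X)\text{ and }g_{j,j}=g_1^j.
\end{equation}

\smallskip
{\it Step 3. Integration over $Y$.}

Let $I:K^*(X)\to K$ be the pull-back to $Y$ followed by the push-forward to the point. It is $K$-linear, and $I(1)=\chi_n(Y)\neq0$. It vanishes on $\fil^{(p-1)m}$, because $Y(\cc)$ has real dimension less than $(p-1)m$.

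The map $I\otimes1:K^*(X\times V)\to K^*(V)$ is the pull-back to $Y\times V$ followed by the push-forward to $V$. Hence it is $K^*(V)$-linear and preserves rational elements. For $a\in R(X)$ and $l\geq0$, put
$$
c_l(a)=(I\otimes1)\bigl((a\otimes1)\cdot s^l\bigr).
$$
This element is rational and lies in $T$. By Proposition \ref{KV}(2), it belongs to $K$. So we get maps $c_l:R(X)\to K$, with $c_0(1)\neq0$.

In characteristic $p$ we have
$$
e^{p-1}=(s-g)^{p-1}=s^{p-1}+\sum_{j=1}^{p-1}g^js^{p-1-j},
$$
and the left hand side lies in $\fil^{(p-1)m}\otimes_KT$. Multiply this equality by $a\otimes1$ and apply $I\otimes1$. Using (\ref{powers}), we obtain the following relation in $T$:
$$
0=c_{p-1}(a)+\sum_{i=1}^{p-1}\Bigl(\,\sum_{j=1}^{i}c_{p-1-j}(a\,g_{j,i})\Bigr)\eta^i.
$$
The powers $1,\eta,\ldots,\eta^{p-1}$ are independent over $K$. Therefore, for all $a\in R(X)$ and $1\leq i\leq p-1$,
$$
c_{p-1-i}(a\,g_1^i)=-\sum_{j=1}^{i-1}c_{p-1-j}(a\,g_{j,i}).
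$$
Since $g_1$ is invertible in $R(X)$, induction on $i$ shows that the maps $c_{p-2},c_{p-3},\ldots,c_0$ are all zero. This contradicts $c_0(1)\neq0$.
\end{proof}

Recall that a {\it $\nu_n$-variety} is a smooth projective variety $X$ of dimension $D$ whose characteristic number $s_D(X)$ is not divisible by $p^2$. Equivalently, its class generates the indecomposables of $\laz\otimes\zz_{(p)}$ in dimension $D$.

\begin{cor}\label{nu}
Let $X$ be a geometrically irreducible $\nu_n$-variety which splits a non-zero element of $K^M_{n+1}(F)/p$. Then $X$ is not algebraic below $2b+1$. In particular, for $p\geq5$, it is not a complete intersection in a projective space.
\end{cor}

\begin{proof}
The map $\laz\to K$ vanishes in dimensions strictly between $0$ and $D$, so it kills the decomposables of dimension $D$. It is non-zero in dimension $D$, since $v$ is a coefficient of the $p$-series. Thus $\chi_n(X)\neq0$, and Theorem \ref{criterion} applies to $Y=X$, as $(p-1)(2b+1)>2D$. A smooth complete intersection of dimension $D$ is algebraic below $D$ by the weak Lefschetz theorem, and $2b+1\leq D$ for $p\geq5$.
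\end{proof}

\section{Complete intersections}

\subsection{Injectivity in the Tsen--Lang range}

Let $X\subset\pp^N_F$ be a complete intersection of multidegree $(d_1,\ldots,d_r)$. Let $q_i$ be the largest power of $p$ dividing $d_i$, and put
$$
\delta(X)=\sum_{i=1}^r(q_i^n-1).
$$

\begin{lem}\label{number}
If $Y$ is a smooth complete intersection with $\dim(Y)=\delta(Y)$, then $\chi_n(Y)\neq0$.
\end{lem}

\begin{proof}
We may compute over $\cc$. The ambient space is $\pp^M$ with $M=\sum_iq_i^n$, and $K^*(\pp^M)=K[h]/(h^{M+1})$, where $h$ is the class of a hyperplane. The class of $Y$ in this ring is $\prod_i[d_i](h)$, where $[d](x)$ is the $d$-series of the formal group law. For $d$ prime to $p$ this series begins with $dx$, and $[p](x)$ begins with $vx^{p^n}$. Composing such series, we see that $[d_i](x)$ begins with a unit multiple of $x^{q_i^n}$. Hence the class of $Y$ is a unit multiple of $h^M$, the class of a point. So its push-forward to $K$ is a unit.
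\end{proof}

\begin{defi}
A complete intersection $X$ is {\it admissible} if there is an integer $c\leq\dim(X)$ such that $X$ is smooth outside a closed subset of codimension greater than $c$, and
$$
c\geq\delta(X),\qquad (p-1)c>2\delta(X).
$$
\end{defi}

This property is preserved by field extensions. It forces $c\geq1$. So $X_{\overline F}$ is connected, Cohen--Macaulay and regular in codimension one, and therefore $X$ is geometrically integral.

\begin{thm}\label{ci}
If $X/F$ is an admissible complete intersection, then $K^M_j(F)/p\to K^M_j(F(X))/p$ is injective for all $j\leq n+1$.
\end{thm}

\begin{proof}
A general linear section $Z\subset X$ of dimension $c$ misses the singular locus. By Bertini's theorem it is a smooth complete intersection of the same multidegree, and it can be chosen over $F$. The local ring of $X$ at the generic point of $Z$ is regular. A regular system of parameters gives a chain of discrete valuations, trivial on $F$, leading from $F(X)$ to $F(Z)$. The corresponding specialisation maps in Milnor K-theory show that $Z$ splits every class split by $X$.

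By the weak Lefschetz theorem, $Z$ is geometrically irreducible and its cohomology in degrees less than $c$ is spanned by the powers of the hyperplane class. So it is algebraic below $c$. Let $Y\subset Z$ be a smooth linear section of dimension $\delta(X)$. Then $\chi_n(Y)\neq0$ by Lemma \ref{number}, and $(p-1)c>2\dim(Y)$. By Theorem \ref{criterion}, $Z$ splits no non-zero class of degree at most $n+1$.
\end{proof}

\begin{cor}\label{ci-range}
Let $X\subset\pp^N_F$ be a smooth complete intersection of positive dimension and of multidegree $(d_1,\ldots,d_r)$. Suppose that either $p\geq5$ and $\sum_id_i^n\leq N$, or $p=3$ and $\sum_id_i^n<N$. Then $X$ is admissible, and so it splits no non-zero element of $K^M_j(F)/p$ with $j\leq n+1$.
\end{cor}

\begin{proof}
Take $c=\dim(X)=N-r$. Then $c\geq1$ and $c\geq\sum_i(d_i^n-1)\geq\delta(X)$, with $c>\delta(X)$ when $p=3$.
\end{proof}

\begin{exa}\label{albert}
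The strict inequality for $p=3$ is needed, at least for $n=1,2$. Let $F=\cc(t_0,t_1,t_2)$, and let $A$ be the cyclic algebra $(t_0,t_1)$ of degree $3$. The cubic $\Nrd_A=0$ in $\pp^8$ has a singular locus of dimension $4$. Its section by a general $\pp^3$ is a smooth cubic surface which splits $\{t_0,t_1\}$.

Now let $J=J(A,t_2)$ be the Albert algebra given by the first Tits construction. Its cubic norm has a non-trivial zero over $E/F$ only if $t_2$ is a reduced norm from $A_E$ \cite[\S39]{KMRT}, and then $\{t_0,t_1,t_2\}$ vanishes in $K^M_3(E)/3$. The singular locus of this cubic in $\pp^{26}$ is a form of the Cayley plane, of dimension $16$. So its section by a general $\pp^9$ is a smooth cubic of dimension $8$ which splits $\{t_0,t_1,t_2\}$. By Corollary \ref{ci-range}, no smooth cubic of dimension at least $9$ splits a non-zero element of $K^M_3(F)/3$.
\end{exa}

\subsection{Consequences for the dimension of fields}

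A field is {\it $p$-special} if the degrees of all its finite extensions are powers of $p$. Every field has a $p$-special algebraic extension of degree prime to $p$, namely the fixed field of a Sylow subgroup of its absolute Galois group.

\begin{thm}\label{field}
Let $p$ be an odd prime and $n\geq1$. Every field $F$ of characteristic zero has an extension $E$ such that:
\begin{itemize}
\item[$(1)$] The map $K^M_j(F)/p\to K^M_j(E)/p$ is injective for $j\leq n+1$.
\item[$(2)$] $E$ is $p$-special and $\cd(E)\leq n+1$.
\item[$(3)$] A complete intersection over $E$ has a rational point if it is admissible, or if its degree is prime to $p$.
\end{itemize}
\end{thm}

\begin{proof}
Call an extension {\it good} if it is injective on $K^M_j/p$ for $j\leq n+1$. Good extensions are closed under composition and under unions of chains. They include algebraic extensions of degree prime to $p$, and function fields of admissible complete intersections, by Theorem \ref{ci}. They also include function fields of norm varieties of symbols of degree $n+2$, by Corollary \ref{symbol}(1) with $n+1$ in place of $n$.

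Let $L$ be a $p$-special field. It contains the $p$-th roots of unity. Well-order the set consisting of all admissible complete intersections over $L$ and all symbols in $K^M_{n+2}(L)/p$. Construct a tower of fields along this set, taking unions at limit steps. At a complete intersection, pass to its function field over the current field. At a symbol which is still non-zero, pass to the function field of its norm variety over the current field. Let $L'$ be a $p$-special extension of degree prime to $p$ of the union of this tower. Then $L'/L$ is good. Over $L'$, all admissible complete intersections defined over $L$ have points, and all elements of $K^M_{n+2}(L)/p$ vanish.

Let $L_0$ be a $p$-special extension of $F$ of degree prime to $p$, and put $L_{i+1}=L_i'$ and $E=\bigcup_iL_i$. Then (1) holds. An irreducible polynomial over $E$ is defined and irreducible over some $L_i$, so $E$ is $p$-special. We have $K^M_{n+2}(E)/p=0$, and hence $H^{n+2}(E,\zz/p)=0$ by the norm residue theorem \cite{Vo11}. As the absolute Galois group of $E$ is a pro-$p$-group, this gives (2).

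An admissible complete intersection over $E$ comes from an admissible one over some $L_i$, so it has a point over $L_{i+1}$. A complete intersection of degree prime to $p$ has a closed point of degree prime to $p$, which is rational because $E$ is $p$-special.
\end{proof}

\begin{cor}\label{main}
For every $n\geq1$ and every prime $p\geq5$ there is a field $E\supset\cc$ with
$$
\cd(E)=\cd_p(E)=n+1
$$
over which every smooth complete intersection of multidegree $(d_1,\ldots,d_r)$ in $\pp^N$ with $\sum_id_i^n\leq N$ has a rational point. In particular, every non-singular form over $E$ of degree $d$ in more than $d^n$ variables has a non-trivial zero. For $p=3$ the same is true with one more variable.
\end{cor}

\begin{proof}
Apply Theorem \ref{field} to $F=\cc(t_0,\ldots,t_n)$. The symbol $\{t_0,\ldots,t_n\}$ stays non-zero modulo $p$ over $E$, so $H^{n+1}(E,\zz/p)\neq0$ by the norm residue theorem. A smooth complete intersection in the stated range is either a rational point or has positive dimension. In the second case it is admissible by Corollary \ref{ci-range}.
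\end{proof}

\begin{rem}
The conditions on $p$ and on the singularities cannot simply be removed. Suppose that $E\supset\cc$, and that all non-singular forms over $E$ of degree $d$ in more than $d^n$ variables have non-trivial zeros. Pfister forms show that $K^M_{n+1}(E)/2=0$. For $n\leq2$, the constructions of Example \ref{albert} show that $K^M_{n+1}(E)/3=0$. Finally, take $n=2$ and $p\geq5$, and let $A=(t_0,t_1)$ have degree $p$. The singular form $\Nrd_A(x)-t_2z^p$ in $p^2+1$ variables has no non-trivial zero over the field of Corollary \ref{main}, since such a zero would kill $\{t_0,t_1,t_2\}$. For $n\geq3$ and $p\geq5$, we do not know whether the field of Corollary \ref{main} can be chosen to be $C_n$.
\end{rem}

\end{document}
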